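\documentclass[a4paper, 12pt]{article}
\usepackage{enumerate, theorem}
\usepackage{amsmath, amsfonts, amssymb}
\usepackage[height=22.5cm, width=15cm]{geometry}
\usepackage{mathrsfs}

\DeclareMathOperator{\Hom}{Hom}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}

\newcommand{\parag}[1]{\paragraph{\sc{#1.}} }

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\begin{document}

\title{Two non-deformability results for Hopf manifolds.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\parag{Abstract}
By controlling the volume of divisors with Gauduchon metrics, as in D. Barlet's article [B.14], we show that a $\mathscr{C}^{\infty}$ limit of Hopf manifolds is a Hopf manifold. Hence, in every dimension, each deformation in the large of a Hopf manifold is a Hopf manifold.\\

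AMS Classification 2020 : 32G05-32J18-32M25

\newpage

\section{Statement of results.}

Our starting point is [B.14]. There D. Barlet, building on D. Popovici [P.13], bounds the volumes of divisors in a family by means of Gauduchon metrics. He concludes that enough divisors survive on the limit fibre to keep its algebraic dimension from dropping. We apply this idea to a different problem, which goes back to Kodaira and Spencer [K-S.58]: to decide whether a given class of compact complex manifolds is preserved by deformations in the large. With no K\"ahler hypothesis on the limit, the answer is known to be positive for projective spaces (Siu [S.89]), for quadrics of dimension at least $3$ (Hwang [Hw.95]) and for complex tori (see Catanese [C.02]). We settle the case of Hopf manifolds.\\

Let $n\geq 2$. A {\bf contraction} of $\C^{n}$ is an automorphism $g$ fixing $0$ whose iterates converge locally uniformly to $0$. The quotient $(\C^{n}\setminus\{0\})/\langle g\rangle$ is a {\bf primary Hopf manifold}. A {\bf Hopf manifold} is a compact connected complex manifold having a primary Hopf manifold as a finite unramified covering. We prove the following two theorems.

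\begin{thm}\label{premier}
Let $M$ be a compact $\mathscr{C}^{\infty}$ manifold and let $(J_{j})$ be a sequence of complex structures on $M$ converging in the $\mathscr{C}^{\infty}$ topology to a complex structure $J$. If each $(M,J_{j})$ is a Hopf manifold, then $(M,J)$ is a Hopf manifold.
\end{thm}

\begin{thm}\label{second}
Let $\pi:\mathcal{X}\to S$ be a proper holomorphic submersion onto a connected complex manifold $S$. If one fibre of $\pi$ is a Hopf manifold (resp. a primary Hopf manifold), then all fibres are.
\end{thm}

\parag{some remarks}
\begin{enumerate}
\item For $n=2$ both theorems follow from Kodaira's theorem that every complex structure on $S^{1}\times S^{3}$ is Hopf [K.66]. For $n\geq 3$ topology does not suffice: Brieskorn and Van de Ven [B-V.68] found other complex structures on $S^{1}\times S^{2n-1}$. Theorem \ref{second} shows that none of these is deformation equivalent to a Hopf manifold. In dimension $n\geq 3$, the closest earlier result we know is Haefliger's description of the {\em small} deformations [H.85]. The recent theorems on limits in [L.26] and [L-S.26] require a K\"ahler fibre, so they do not apply here.
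\item Theorem \ref{premier} contains Siu's theorem on $\P_{m}$, even for $\mathscr{C}^{\infty}$ limits; see the final remark of section 4. Our proof does not use Siu's theorem. But we owe to [S.89] and [Hw.95] the idea of passing to the limit in a twisted vector field and studying its orbits.
\item Both theorems become false after blowing up one point: there are minimal surfaces with $b_{2}=1$ which are limits of blown-up Hopf surfaces [Ka.78]. The algebraic dimension can also drop at limits of blown-up Hopf surfaces [F-P.10].
\item The proof has two key points. First, the multipliers of the contraction are governed by volumes of divisors, and Gauduchon metrics keep these volumes bounded above and below. So polynomials have limits. These limits could a priori have common zeros, and the limits of the coordinates could be dependent. The second point is to exclude this. We do so by finding a point where the limit of an Euler vector field is tangent to the limit of a translation.
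\end{enumerate}

\section{Limits of polynomials and of vector fields.}

\subsection{The case of one Hopf manifold.}

We use the Poincar\'e--Dulac theorem in the following form (see [R-R.88] and [Be.06]). Let $g$ be an automorphism of an $n$-dimensional complex manifold, with a fixed point at which all eigenvalues have modulus $<1$. Then the basin of attraction of this point is biholomorphic to $\C^{n}$, by a map which conjugates $g$ to a contraction
\begin{equation}\label{normal}
g(z)=\big(\lambda_{1}z_{1},\ \lambda_{2}z_{2}+P_{2}(z_{1}),\ \dots,\ \lambda_{n}z_{n}+P_{n}(z_{1},\dots,z_{n-1})\big).
\end{equation}
Here $1>|\lambda_{1}|\geq\dots\geq|\lambda_{n}|>0$, and each monomial $z^{a}$ of the polynomial $P_{i}$ satisfies $\lambda^{a}=\lambda_{i}$. The $\lambda_{i}$ are the {\bf multipliers} of $g$.

In these coordinates $g^{*}$ acts triangularly on polynomials, with eigenvalues $\lambda^{a}$. Writing $\partial_{i}=\partial/\partial z_{i}$ and $\Omega=dz_{1}\wedge\dots\wedge dz_{n}$, we have
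\begin{equation}\label{eigen}
g^{*}z_{1}=\lambda_{1}z_{1},\qquad g_{*}\partial_{n}=\lambda_{n}\partial_{n},\qquad g^{*}\Omega=\lambda_{1}\cdots\lambda_{n}\,\Omega .
\end{equation}

\subsection{The case of a sequence.}

Until the proofs of the two theorems, we are in the situation of theorem \ref{premier} and the manifolds $X_{j}:=(M,J_{j})$ are {\em primary} Hopf manifolds. Put $X:=(M,J)$. We extract subsequences without changing notation.

Near each point, any system of $J$-holomorphic coordinates is a $\mathscr{C}^{\infty}$ limit of systems of $J_{j}$-holomorphic coordinates [N-W.63]. So the theorems of Montel and Hurwitz can be applied along the sequence.

Let $\tilde M$ be the universal covering of $M$, and let $\tilde X_{j}$ and $\tilde X$ denote $\tilde M$ with the lifted structures. We may assume that the same generator $g$ of the deck group $\Z$ is the contraction for all $j$. Fix a smooth function $\rho:\tilde M\to\R$ with
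$$\rho\circ g=\rho-1 .$$
It is proper. Tensors on $\tilde M$ are measured with a metric lifted from $M$.

We identify $\tilde X_{j}$ with $\C^{n}\setminus\{0\}$, using coordinates $z$ (depending on $j$) in which $g$ has the form (\ref{normal}), with multipliers $\lambda_{i,j}$. The origin corresponds to the end $\rho\to-\infty$. Put $w_{i,j}:=-\log|\lambda_{i,j}|$. We shall prove in paragraph 4.1 that there are constants $c,C$ with
\begin{equation}\label{B}
0<c\leq w_{1,j}\leq\dots\leq w_{n,j}\leq C\qquad\text{for all } j. \tag{B}
\end{equation}
{\em In the rest of this section and in section 3 we assume} (\ref{B}).\\

We may suppose that $\lambda_{i,j}$ converges, and we put $w_{i}:=\lim w_{i,j}>0$. By (\ref{B}) only finitely many monomials can occur in the $P_{i}$. So, after extraction, each monomial $z^{a}$ occurring in $P_{i}$ satisfies
\begin{equation}\label{res}
\langle a,w\rangle=w_{i}.
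\end{equation}
Let $\Lambda\subset\R$ be the free abelian group generated by the $w_{i}$. For $s>0$ let $E_{j}(s)$ be the space of functions on $\tilde X_{j}$ spanned by the monomials $z^{a}$ with $\langle a,w\rangle=s$. Its dimension $d(s)$ does not depend on $j$. We only consider those $s$ with $d(s)\neq 0$. They form a discrete subset of $\R$ contained in $\Lambda$, and
\begin{equation}\label{growth}
\sum_{s\leq m}d(s)\asymp m^{n}\qquad (m\to\infty).
\end{equation}
By (\ref{res}), $E_{j}(s)$ is stable under $g^{*}$. For a function $f$ on $\tilde M$ put $\Vert f\Vert_{t}:=\sup_{\rho\leq t}|f|$.

\parag{Claim 1} After extraction, $E_{j}(s)$ has for each $s$ a basis converging in $\mathscr{C}^{\infty}_{loc}$ to a basis of a $d(s)$-dimensional space $E(s)$ of holomorphic functions on $\tilde X$. This space is stable under $g^{*}$, all the eigenvalues of $g^{*}$ on it have modulus $e^{-s}$, and its elements tend uniformly to $0$ when $\rho\to-\infty$.

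\parag{proof} Give $E_{j}(s)$ the norm $\Vert\cdot\Vert_{0}$. As $\Vert g^{*}f\Vert_{t}=\Vert f\Vert_{t-1}$, the operator $g^{*}$ has norm at most $1$. The moduli of its eigenvalues tend to $e^{-s}$, so its determinant stays away from $0$. The dimension being fixed, $(g^{*})^{-1}$ is bounded independently of $j$.

Hence the unit balls of the $E_{j}(s)$ are uniformly bounded on each set $\{\rho\leq t\}$, and Montel's theorem applies. By the maximum principle on $\C^{n}$, the norm $\Vert f\Vert_{t}$ is attained on the compact set $\{\rho=t\}$, so it passes to the limit. Therefore Auerbach bases converge to linearly independent functions, and the matrices of $g^{*}$ converge. Finally $\Vert f\Vert_{-p}=\Vert (g^{*})^{p}f\Vert_{0}\to 0$ for $f\in E(s)$ and $p\to+\infty$. A diagonal extraction takes care of all $s$. $\hfill\blacksquare$\\

The sum of $\C$ and of the $E(s)$ is direct, because the eigenvalues differ. By the identity theorem its elements are determined by their restriction to any non-empty open set. This gives the following property.
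\begin{itemize}
\item[$(*)$] Let $f_{j}$ be polynomials in $z$ of bounded degree. If $(f_{j})$ converges on some non-empty open set of $\tilde M$, then it converges on $\tilde M$, and so does its component in $\C$ and in each $E_{j}(s)$.
\end{itemize}
By (\ref{growth}) and lemma \ref{jets} of the appendix, there is an integer $C_{1}$ with the following property.
\begin{itemize}
\item[$(**)$] Let $m\geq 1$ be an integer and let $E\subset\bigoplus_{s\leq m}E(s)$ be stable under $g^{*}$. At every point of $\tilde X$, the jets of order $C_{1}m$ of the elements of $E$ form a space of dimension at least $\frac12\dim E$.
\end{itemize}

\parag{Claim 2} There are $n$ functions in $\bigcup_{s}E(s)$ whose differentials are independent at the generic point of $\tilde X$.

\parag{proof} Let $p$ be the maximal rank of the span of all these differentials at a point. Near a point where it is attained, all our functions depend only on $p$ local coordinates. Their jets of order $C_{1}m$ then span a space of dimension $O(m^{p})$. By $(**)$ and (\ref{growth}) we get $p=n$. $\hfill\blacksquare$\\

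For $\ell\in\Hom(\Lambda,\R)$ consider on $\tilde X_{j}$ the Euler vector field
$$\xi_{\ell,j}:=\sum_{i}\ell(w_{i})\,z_{i}\partial_{i}.$$
It acts on $E_{j}(s)$ as multiplication by $\ell(s)$. By (\ref{res}) it is $g$-invariant, so it descends to $X_{j}$.

\parag{Claim 3} After extraction, $\xi_{\ell,j}$ converges for each $\ell$ to a holomorphic vector field $\xi_{\ell}$ on $X$, which is linear in $\ell$ and acts on $E(s)$ by $\ell(s)$. If all the $\ell(w_{i})$ are positive, $\xi_{\ell}$ has no zero. If moreover they are integers, $\xi_{\ell}$ generates an action of $\C^{*}$ on $\tilde X$, and all the isotropy groups of the unit circle have order at most $\max_{i}\ell(w_{i})$.

\parag{proof} Suppose that the sup norm of $\xi_{\ell,j}$ on $M$ is unbounded. Dividing by this norm and passing to the limit, we get a non-zero holomorphic vector field which kills every $E(s)$. This contradicts claim 2. So we can extract a limit for $\ell$ in a basis of $\Hom(\Lambda,\R)$, and then for all $\ell$.

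The flows of the $\xi_{\ell,j}$ in imaginary time define actions of the torus $\Hom(\Lambda,\R)/\Hom(\Lambda,2\pi\Z)$ on $M$ and on $\tilde M$. They converge in $\mathscr{C}^{\infty}$ to the action defined by the $\xi_{\ell}$. By Palais' theorem [Pa.61], two sufficiently close actions of a compact Lie group on a compact manifold are conjugate by a diffeomorphism close to the identity. Such a diffeomorphism lifts to $\tilde M$. The remaining assertions only concern the torus action, and they are clear on $\C^{n}\setminus\{0\}$. $\hfill\blacksquare$\\

Choose constants $c_{j}>0$ such that the vector field $V_{j}:=c_{j}\partial_{n}$ has sup norm $1$ on $\{0\leq\rho\leq 1\}$. By (\ref{eigen}) and (\ref{B}), we may assume that $V_{j}$ converges on $\tilde M$ to a holomorphic vector field $V\not\equiv 0$ on $\tilde X$, and we have
\begin{equation}\label{V}
|V|\leq C_{2}\,e^{-w_{n}\rho},\qquad [\xi_{\ell},V]=-\ell(w_{n})V,\qquad V\big(E(s)\big)\subset E(s-w_{n}).
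\end{equation}
In the last formula $E(0):=\C$, and $E(s'):=0$ if no monomial has weight $s'$.

\parag{Claim 4} Assume that the numbers $k_{i}:=\ell(w_{i})$ are positive integers, and that at some point $x_{0}\in\tilde X$ we have $V(x_{0})=\alpha\,\xi_{\ell}(x_{0})$ with $\alpha\neq0$. Then $X$ is a primary Hopf manifold.

\parag{proof} The vector field $\eta:=\xi_{\ell}-\alpha^{-1}V$ vanishes at $x_{0}$. It is the limit of $\eta_{j}:=\xi_{\ell,j}-\alpha^{-1}V_{j}$. Now $\eta_{j}$ is the Euler field with weights $k_{1},\dots,k_{n}$ centred at a point $a_{j}$ of the $z_{n}$-axis, so its flow in imaginary time is $2\pi$-periodic.

On a small neighbourhood of $x_{0}$ the maps $\exp(i\theta\eta)$, $0\leq\theta\leq2\pi$, are defined, and they are the limits of the maps $\exp(i\theta\eta_{j})$. So $\eta$ generates a circle action near its zero $x_{0}$. By Cartan's linearization theorem there are holomorphic coordinates $\varphi_{1},\dots,\varphi_{n}$ centred at $x_{0}$ and integers $p_{i}$ with $\eta\varphi_{i}=p_{i}\varphi_{i}$.

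Choose $J_{j}$-holomorphic coordinates $\varphi_{i,j}$ converging to $\varphi_{i}$, and put
$$y_{i,j}:=\frac{1}{2\pi}\int_{0}^{2\pi}e^{-\sqrt{-1}\,p_{i}\theta}\ \varphi_{i,j}\circ\exp(\sqrt{-1}\,\theta\eta_{j})\,d\theta .$$
On a fixed neighbourhood of $x_{0}$ these functions are $J_{j}$-holomorphic, converge to $\varphi_{i}$, and satisfy $\eta_{j}y_{i,j}=p_{i}y_{i,j}$. So for large $j$ the map $y_{j}:=(y_{1,j},\dots,y_{n,j})$ is a coordinate system which vanishes at some point near $x_{0}$. This point is a zero of $\eta_{j}$, so it is $a_{j}$. Comparing the linear parts of $\eta_{j}$ there, we get $p_{i}=k_{i}$ after reordering.

It follows that $y_{i,j}$ is a weighted homogeneous polynomial of degree $k_{i}$ in $z-a_{j}$. The weights are positive and $y_{j}$ is invertible near $a_{j}$. Hence $y_{j}$ is a polynomial automorphism of $\C^{n}$, and the degrees of $y_{j}$ and $y_{j}^{-1}$ are bounded.

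By $(*)$ the maps $y_{j}$ converge on $\tilde M$ to a holomorphic map $y:\tilde X\to\C^{n}$. Their values $b_{j}$ at $z=0$ converge to a point $b$, and $y\to b$ when $\rho\to-\infty$. The $y_{j}$ are injective and $y$ is invertible near $x_{0}$. So by Hurwitz's theorem $y$ is an isomorphism onto an open set $D\subset\C^{n}$.

The polynomial automorphisms $y_{j}\circ g\circ y_{j}^{-1}$ and their inverses have bounded degree and converge on $D$. So they converge to a polynomial automorphism $\hat g$ and to its inverse, and $\hat g\circ y=y\circ g$. The point $b$ is fixed by $\hat g$, with eigenvalues of moduli $e^{-w_{i}}<1$. Let $\mathcal{B}$ be its basin of attraction.

We have $D\subset\mathcal{B}$ because $\hat g^{p}(y(x))=y(g^{p}x)\to b$, and $b\notin D$ because $g$ has no fixed point. So $X=D/\langle\hat g\rangle$ is open and compact in $(\mathcal{B}\setminus\{b\})/\langle\hat g\rangle$. By paragraph 2.1 the latter is a connected primary Hopf manifold, hence it is equal to $X$. $\hfill\blacksquare$

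\parag{Conclusion} To prove that $X$ is a Hopf manifold, two facts are enough:
\begin{enumerate}[i)]
\item the bound (\ref{B});
\item for some $\ell$ with positive integer values on the $w_{i}$, the existence of a point at which $V$ is non-zero and tangent to $\xi_{\ell}$.
\end{enumerate}

\section{Properness of an action of $\C^{*}$ on the limit.}

\setcounter{thm}{0}

On $\tilde X_{j}$ the flow of an Euler field with positive weights runs from one end to the other. This property does not automatically pass to the limit, since the functions in the $E(s)$ give no information on the set of their common zeros. We recover it by counting jets.

Let $\iota:\Lambda\to\R$ be the inclusion, and let $h$ be the time one map of $\xi_{\iota}$. It is an automorphism of $\tilde X$ which commutes with $g$, and $h^{*}=e^{s}$ on $E(s)$.

\begin{lemma}\label{drift}
When $p\to+\infty$, the functions $\frac1p(\rho\circ h^{p}-\rho)$ converge uniformly to $1$.
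\end{lemma}

\parag{Proof} These functions are the Birkhoff averages of $\rho\circ h-\rho$, which is a continuous function on $M$. So it is enough to show that
$$\delta:=\int_{M}(\rho\circ h-\rho)\,d\mu$$
equals $1$ for each ergodic $h$-invariant probability measure $\mu$ on $M$.

Recall that $\xi_{\iota}$ has no zero. Let $\mathcal{N}\subset T^{*}X$ be its annihilator, a bundle of rank $n-1$. Fix an integer $m$ and put $r:=C_{1}m$. For $s\leq m$ let $\mathcal{J}(s)$ be the bundle of $r$-jets of the germs of holomorphic functions $f$ with $\xi_{\iota}f=sf$. In local coordinates $(t,u)$ with $\xi_{\iota}=\partial/\partial t$, these germs are the functions $e^{st}\varphi(u)$. So the order of vanishing filters $\mathcal{J}(s)$, with quotients ${\rm Sym}^{q}\mathcal{N}$ for $0\leq q\leq r$. All these bundles live on $M$, and $h$ acts on them through $(h^{-1})^{*}$.

We apply the two-sided theorem of Oseledets [O.68] to these actions. Let $\chi=(\chi_{1},\dots,\chi_{n-1})$ be the Lyapunov exponents of $\mathcal{N}$, with multiplicities. Then those of $\mathcal{J}(s)$, with multiplicities, are the numbers
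$$\langle a,\chi\rangle,\qquad a\in\N^{n-1},\quad |a|\leq r .$$

Let $x\in\tilde X$ lie over a $\mu$-generic point. Write $h^{p}x=g^{-m_{p}}x_{p}$ with $0\leq\rho(x_{p})<1$. By Birkhoff's theorem $m_{p}/p\to\delta$ when $p\to\pm\infty$. For $f\in E(s)$, the image under $h^{p}$ of the jet of $f$ at $x$ is the jet of $e^{-ps}f$ at $h^{p}x$. Its norm is the norm of the jet of $e^{-ps}(g^{*})^{-m_{p}}f$ at $x_{p}$. By claim 1 this is at most
$$\exp\big(ps(\delta-1)+o(|p|)\big)\qquad\text{when } p\to+\infty\ \text{ and when } p\to-\infty .$$
As this holds in both directions, the jet of $f$ at $x$ belongs to the Oseledets space of exponent $s(\delta-1)$. Property $(**)$ now gives
$$\tfrac12\,d(s)\leq\#\{a\in\N^{n-1}\ :\ |a|\leq r,\ \langle a,\chi\rangle=s(\delta-1)\}.$$
If $\delta\neq1$, the sets on the right are disjoint for distinct values of $s$. Then $\sum_{s\leq m}d(s)\leq2(C_{1}m+1)^{n-1}$ for all $m$, which contradicts (\ref{growth}). $\hfill\blacksquare$

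\begin{prop}\label{propre}
There exists $\ell\in\Hom(\Lambda,\Z)$ with $0<\ell(w_{i})\leq\ell(w_{n})$ for all $i$, such that the action of $\C^{*}$ on $\tilde X$ generated by $\xi_{\ell}$ is proper and has a compact quotient $Y$. Its isotropy groups are cyclic of order at most $\ell(w_{n})$.
\end{prop}

\parag{Proof} By lemma \ref{drift} there is $p>0$ with $\rho\circ\exp(p\,\xi_{\iota})\geq\rho+2$. As $M$ is compact, $\rho\circ\exp(p\,\xi_{\ell})\geq\rho+1$ for $\ell$ near $\iota$. The inequalities $0<\ell(w_{i})\leq\ell(w_{n})$ also hold for $\ell$ near $\iota$. Choose such an $\ell$ with rational values and clear denominators.

For the resulting action, $\rho(t\cdot x)-\rho(x)$ tends uniformly to $+\infty$ when $t\to\infty$ and to $-\infty$ when $t\to0$. So the action is proper, and each orbit meets the compact set $\{\rho=0\}$. The isotropy groups are compact, so they lie in the unit circle, and claim 3 bounds their order. $\hfill\blacksquare$

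\parag{Remark} By the slice theorem [Ho.63], $Y$ is a complex space. An orbit with isotropy group $\mu_{e}$ has an invariant neighbourhood $(\C^{*}\times B)/\mu_{e}$, where $B$ is a ball in $\C^{n-1}$ on which $\mu_{e}$ acts linearly. In the coordinates $(t,u)$ of $\C^{*}\times B$ the orbit is $\{u=0\}$ and $\xi_{\ell}=t\,\partial/\partial t$. The function $t^{e}$ is well defined on this neighbourhood.

\section{Adaptation of two key ideas of [B.14] and [S.89].}

We now establish the two conditions in the conclusion of section 2.

\subsection{The volume of divisors.}

This paragraph does not use (\ref{B}). By [G.77] each conformal class of Hermitian metrics on a compact connected complex manifold contains a metric $\gamma$ with $dd^{c}\gamma^{n-1}=0$. The conformal factor spans the kernel of an elliptic operator. As this kernel has dimension one, the normalized factor depends continuously on the data. So we have Gauduchon metrics $\gamma_{j}$ on $X_{j}$ converging in $\mathscr{C}^{\infty}$ to a Gauduchon metric $\gamma$ on $X$. We normalize $dd^{c}=\frac{i}{\pi}\partial\bar\partial$, and we write $dd^{c}_{j}$ for this operator on $X_{j}$.

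\begin{prop}\label{vol}
The bound {\rm (\ref{B})} holds.
\end{prop}

\parag{proof} The form $dd^{c}_{j}\rho$ descends to $M$. The numbers
$$\nu_{j}:=\int_{M}dd^{c}_{j}\rho\wedge\gamma_{j}^{n-1}$$
converge to the analogous number $\nu$ for $X$.

Let $D_{j}\subset X_{j}$ be the image of $\{z_{1}=0\}$. It is a compact hypersurface, and it is not empty since $n\geq2$. By (\ref{eigen}) the function $u_{j}:=w_{1,j}^{-1}\log|z_{1}|-\rho$ descends to $M$. The Poincar\'e--Lelong formula gives
\begin{equation}\label{PL}
dd^{c}_{j}\rho+dd^{c}_{j}u_{j}=w_{1,j}^{-1}\,[D_{j}] .
\end{equation}
Since $\gamma_{j}$ is Gauduchon, we obtain $\int_{D_{j}}\gamma_{j}^{n-1}=w_{1,j}\,\nu_{j}$. Lelong's lower bound for the volume of an analytic set in a ball, applied in converging coordinates, gives a constant $c_{0}$ with
\begin{equation}\label{low}
w_{1,j}\,\nu_{j}\geq c_{0}>0 .
\end{equation}

By (\ref{eigen}) again, the function $\log|\Omega|_{\gamma_{j}}-(\sum_{i}w_{i,j})\rho$ descends to $M$. As $\Omega$ has no zero, $dd^{c}_{j}\log|\Omega|_{\gamma_{j}}$ is the first Chern form $c_{1}(X_{j},\gamma_{j})$. Therefore
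\begin{equation}\label{up}
\Big(\sum_{i}w_{i,j}\Big)\,\nu_{j}=\int_{M}c_{1}(X_{j},\gamma_{j})\wedge\gamma_{j}^{n-1},
\end{equation}
and the right hand side converges. In view of (\ref{low}) and (\ref{up}), it remains to prove that $\nu\neq0$.

Assume $\nu=0$. Then the positive current (\ref{PL}) has mass $\nu_{j}\to0$. So the measures $dd^{c}_{j}u_{j}\wedge\gamma_{j}^{n-1}$ have bounded mass. The elliptic operators $u\mapsto dd^{c}_{j}u\wedge\gamma_{j}^{n-1}$ converge, and their kernels, like that of their limit, consist of the constants. So, after subtracting its mean value and extracting, $u_{j}$ converges in $L^{1}$ to a function $u$ with $dd^{c}(\rho+u)=0$.

Then $\omega:=\partial(\rho+u)$ is a closed holomorphic $1$-form on $X$, and $\omega\neq0$ because $\rho$ is unbounded. The real part of a non-zero multiple of $\omega$ is never exact, since pluriharmonic functions on $X$ are constant. Hence $b_{1}(M)\geq2$, whereas $\pi_{1}(M)=\Z$. $\hfill\blacksquare$

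\subsection{The orbits of the vector field $V$.}

Take $\ell$ as in proposition \ref{propre}, and put $\xi:=\xi_{\ell}$ and $k:=\ell(w_{n})$.

\begin{prop}\label{radial}
There is a point of $\tilde X$ at which $V$ is a non-zero multiple of $\xi$.
\end{prop}

\parag{proof} By claim 2 we can choose $m$ so large that a basis $f_{1},\dots,f_{N}$ of $\bigoplus_{0<s\leq m}E(s)$ defines a map $F:\tilde X\to\C^{N}$ of generic rank $n$. We take each $f_{q}$ in one of the $E(s)$. Then $F$ is equivariant for a linear action of $\C^{*}$ on $\C^{N}$ with positive weights. By (\ref{V}), $V$ acts nilpotently on the span of $1,f_{1},\dots,f_{N}$. So $F$ sends $V$ to an affine vector field $v$ on $\C^{N}$ whose flow is polynomial in the time $\tau$.

The orbit of $0$ under $v$ lies in an algebraic curve, and $n\geq2$. So we can choose $x\in\tilde X$ such that $V(x)\neq0$, $F$ is an immersion at $x$, and $F(x)$ is not on this orbit. Then
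$$P(\tau):=\exp(\tau v)F(x)$$
is a non-constant polynomial map which never vanishes.\\

{\em The integral curve $x(\tau)$ of $V$ through $x$ is defined on the whole of $\C$.} Follow it along a segment in the $\tau$-plane. We have $F(x(\tau))=P(\tau)$, and $F\to0$ when $\rho\to-\infty$. So $\rho(x(\tau))$ stays bounded below. By (\ref{V}) the speed of the curve is then bounded, and the metric of $\tilde M$ is complete.

If the image of this curve in $Y$ is a point, then $V(x)$ is a multiple of $\xi(x)$ and we are done. Assume that it is not a point.\\

{\em The image of $x(\tau)$ in $Y$ has a limit when $\tau\to\infty$.} The Zariski closure $Z$ of $\C^{*}\cdot P(\C)$ has dimension at most $2$. The curve $x(\C)$ is contained in an irreducible component $\Sigma$ of $F^{-1}(Z)$, and $\Sigma$ is invariant under $\C^{*}$. As $F$ is an immersion at $x\in\Sigma$, we have $\dim\Sigma\leq2$. Our assumption forces $\dim\Sigma=2$. So $\Gamma:=\Sigma/\C^{*}$ is an irreducible compact curve in $Y$.

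Since $F(\Sigma)$ has dimension $2$, some quotient $\psi$ of weight zero of a power of one $f_{q}$ by a power of another is a non-constant meromorphic function on $\Gamma$. Lift the non-constant map $\C\to\Gamma$ to the normalization of $\Gamma$. Its composite with the finite map $\psi$ is a rational function of $\tau$. So its cluster set at infinity is finite. This set is also connected, hence it is a single point.\\

{\em Study near the limit.} Take a neighbourhood $(\C^{*}\times B)/\mu_{e}$ of the limit orbit, as in the remark of section 3. By proposition \ref{propre} we have $e\leq k$. As $[\xi,V]=-kV$, on $\C^{*}\times B$ we can write
$$V=t^{-k}\Big(\alpha(u)\,t\frac{\partial}{\partial t}+\sum_{i}\beta_{i}(u)\frac{\partial}{\partial u_{i}}\Big)$$
with $\alpha$ and the $\beta_{i}$ holomorphic on $B$.

For $|\tau|$ large, $x(\tau)$ lies in this neighbourhood and $u(\tau)\to0$. Each $f_{q}$ is a positive power of $t$ times a holomorphic function of $u$, and $P(\tau)\to\infty$. So $t(\tau)\to\infty$. The function $R(\tau):=t(\tau)^{e}$ is single valued, so it has a pole at infinity. On the other hand
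$$R'(\tau)=e\,\alpha(u(\tau))\,t(\tau)^{e-k}$$
is bounded, because $e\leq k$. Hence the pole is simple and $R'$ has a non-zero limit. This forces $e=k$ and $\alpha(0)\neq0$.

Finally $u(\tau)$ is a holomorphic function of $\tau^{-1/e}$ which vanishes at infinity, so $\tau u'(\tau)\to0$. Thus
$$\beta_{i}(u(\tau))=R(\tau)\,u_{i}'(\tau)\to0,$$
and $\beta_{i}(0)=0$ for all $i$. At the point $(t,u)=(1,0)$ we have $V=\alpha(0)\,\xi$ with $\alpha(0)\neq0$. $\hfill\blacksquare$

\parag{Proofs of the two theorems}
If the $X_{j}$ are primary, theorem \ref{premier} follows from propositions \ref{vol} and \ref{radial} and from the conclusion of section 2.

In general, choose an infinite cyclic subgroup $\langle g\rangle$ of finite index in $\pi_{1}(M)$. For each $j$, Hartogs' theorem extends $g$ from $\tilde X_{j}\simeq\C^{n}\setminus\{0\}$ to an automorphism of $\C^{n}$ fixing $0$. Some non-zero power of $g$ is a contraction, so $g$ or $g^{-1}$ is a contraction. The primary case therefore applies to the finite covering $\tilde M/\langle g\rangle$. This proves theorem \ref{premier}.

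For theorem \ref{second}, trivialize $\pi$ locally in the $\mathscr{C}^{\infty}$ sense. The set of points of $S$ whose fibre is a Hopf manifold is closed by theorem \ref{premier}. By [H.85] every sufficiently small deformation of a primary Hopf manifold is a primary Hopf manifold. Applying this to a finite covering, we see that our set is also open. So it is equal to $S$. A Hopf manifold with fundamental group $\Z$ is primary by the previous paragraph, and this gives the statement on primary manifolds. $\hfill\blacksquare$

\parag{Remark} Let $Y_{0}$ be a $\mathscr{C}^{\infty}$ limit of manifolds $Y_{j}\simeq\P_{m}$, $m\geq1$. Remove the zero section from the canonical bundle of $Y_{j}$, and divide by the multiplication by $2$. We get Hopf manifolds which converge to the manifold built in the same way from $Y_{0}$. By theorem \ref{premier}, $Y_{0}$ is the quotient of $\C^{m+1}\setminus\{0\}$ by a free and proper holomorphic action of $\C^{*}$. This action extends to the origin and is linearizable there. Its weights are $\pm1$ by freeness, and they have the same sign by properness. So $Y_{0}$ contains $\P_{m}$ as an open subset, and $Y_{0}\simeq\P_{m}$. This recovers the theorem of [S.89].

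\newpage

\section{Appendix}

\setcounter{thm}{0}

We prove the estimate on jets used in section 2. It is a variant of the counting argument in Siegel's theorem on meromorphic functions [Si.55]. We keep the notation $\tilde X$, $g$, $\rho$ and $\Vert\cdot\Vert_{t}$ of paragraph 2.2.

\begin{lemma}\label{jets}
There is a constant $C_{0}$ with the following property. Let $m\geq1$, and let $E$ be a space of holomorphic functions on $\tilde X$, of finite dimension $D\geq1$, whose elements are bounded on $\{\rho\leq0\}$. Assume that $E$ is stable under $g^{*}$ and that the eigenvalues of $g^{*}$ on $E$ have modulus at least $e^{-m}$. Assume also that $\Vert f\Vert_{0}=\sup_{\rho=0}|f|$ for $f\in E$. If $r\geq C_{0}(m+\log D)$, then at each point of $\tilde X$ the $r$-jets of the elements of $E$ form a space of dimension at least $D/2$.
\end{lemma}

The hypothesis on $\Vert f\Vert_{0}$ follows from the maximum principle when the elements of $E$ tend to $0$ as $\rho\to-\infty$.

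\parag{proof} As $E$ is stable under $g^{*}$, we may assume that the point $x$ lies in the compact set $K:=\{-1\leq\rho\leq0\}$. Choose a connected, relatively compact open neighbourhood $O$ of $K$, and an integer $t_{0}\geq1$ with $O\subset\{\rho\leq t_{0}\}$.

Cover $K$ by finitely many coordinate balls which are small compared with charts contained in $O$. Let $f\in E$ have zero $r$-jet at $x$. The Schwarz lemma gives $|f|\leq2^{-r}\Vert f\Vert_{t_{0}}$ on one of these balls. The two constants theorem in $O$ propagates this estimate to $K$. So there is $\theta\in\,]0,1[$, independent of $x$, $r$ and $E$, such that
$$\Vert f\Vert_{0}\leq\theta^{r}\,\Vert f\Vert_{t_{0}}$$
for every $f$ in the kernel $E'$ of the $r$-jet map at $x$.

Put $T:=(g^{*})^{-t_{0}}$. Then $\Vert Tf\Vert_{0}=\Vert f\Vert_{t_{0}}\geq\Vert f\Vert_{0}$ on $E$, and $|\det T|\leq e^{t_{0}mD}$. By John's theorem there is a Hermitian norm $H$ on $E$ with $H\leq\Vert\cdot\Vert_{0}\leq\sqrt{D}\,H$. We get
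$$H(Tf)\geq D^{-1/2}H(f)\ \text{ on } E,\qquad H(Tf)\geq D^{-1/2}\theta^{-r}H(f)\ \text{ on } E'.$$
The product of the singular values of $T$ is $|\det T|$. Therefore
$$D^{-D/2}\,\theta^{-r\dim E'}\leq e^{t_{0}mD}.$$
If $\dim E'>D/2$, this gives $r\log(1/\theta)<2t_{0}m+\log D$. So $C_{0}:=2t_{0}/\log(1/\theta)$ has the required property. $\hfill\blacksquare$

\newpage

\section{References}

\begin{enumerate}

\item[{[B.14]}] Barlet, D. {\it Two semi-continuity results for the algebraic dimension of compact complex manifolds}, arXiv preprint, April 2014.

\item[{[Be.06]}] Berteloot, F. {\it M\'ethodes de changement d'\'echelles en analyse complexe}, Ann. Fac. Sci. Toulouse Math. (6) 15 (2006), pp.427-483.

\item[{[B-V.68]}] Brieskorn, E. and Van de Ven, A. {\it Some complex structures on products of homotopy spheres}, Topology 7 (1968), pp.389-393.

\item[{[C.02]}] Catanese, F. {\it Deformation types of real and complex manifolds}, in Contemporary trends in algebraic geometry and algebraic topology, World Scientific, 2002, pp.195-238.

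\item[{[F-P.10]}] Fujiki, A. and Pontecorvo, M. {\it Non-upper-semicontinuity of algebraic dimension for families of compact complex manifolds}, Math. Ann. 348 (2010), pp.593-599.

\item[{[G.77]}] Gauduchon, P. {\it Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris, S\'er. A 285 (1977), pp.387-390.

\item[{[H.85]}] Haefliger, A. {\it Deformations of transversely holomorphic flows on spheres and deformations of Hopf manifolds}, Compositio Math. 55 (1985), pp.241-251.

\item[{[Ho.63]}] Holmann, H. {\it Komplexe R\"aume mit komplexen Transformationsgruppen}, Math. Ann. 150 (1963), pp.327-360.

\item[{[Hw.95]}] Hwang, J.-M. {\it Nondeformability of the complex hyperquadric}, Invent. Math. 120 (1995), pp.317-338.

\item[{[Ka.78]}] Kato, Ma. {\it Compact complex manifolds containing ``global'' spherical shells I}, Proc. Int. Symp. on Algebraic Geometry (Kyoto 1977), Kinokuniya, 1978, pp.45-84.

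\item[{[K.66]}] Kodaira, K. {\it Complex structures on $S^{1}\times S^{3}$}, Proc. Nat. Acad. Sci. U.S.A. 55 (1966), pp.240-243.

\item[{[K-S.58]}] Kodaira, K. and Spencer, D. C. {\it On deformations of complex analytic structures I, II}, Ann. of Math. 67 (1958), pp.328-466.

\item[{[L.26]}] Li, M.-L. {\it Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.

\item[{[L-S.26]}] Liu, K. and Shen, Y. {\it Families of compact complex manifolds with a K\"ahler fibre}, arXiv:2612.03350.

\item[{[N-W.63]}] Nijenhuis, A. and Woolf, W. B. {\it Some integration problems in almost-complex and complex manifolds}, Ann. of Math. 77 (1963), pp.424-489.

\item[{[O.68]}] Oseledets, V. I. {\it A multiplicative ergodic theorem. Lyapunov characteristic numbers for dynamical systems}, Trans. Moscow Math. Soc. 19 (1968), pp.197-231.

\item[{[Pa.61]}] Palais, R. S. {\it Equivalence of nearby differentiable actions of a compact group}, Bull. Amer. Math. Soc. 67 (1961), pp.362-364.

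\item[{[P.13]}] Popovici, D. {\it Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent. Math. 194 (2013), pp.515-534.

\item[{[R-R.88]}] Rosay, J.-P. and Rudin, W. {\it Holomorphic maps from $\C^{n}$ to $\C^{n}$}, Trans. Amer. Math. Soc. 310 (1988), pp.47-86.

\item[{[Si.55]}] Siegel, C. L. {\it Meromorphe Funktionen auf kompakten analytischen Mannigfaltigkeiten}, Nachr. Akad. Wiss. G\"ottingen (1955), pp.71-77.

\item[{[S.89]}] Siu, Y.-T. {\it Nondeformability of the complex projective space}, J. Reine Angew. Math. 399 (1989), pp.208-219; errata, ibid. 431 (1992), pp.65-74.

\end{enumerate}

\end{document}
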